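\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dd}{\mathrm d}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}

\title{Spectral rigidity of complex projective space\\ without the K\"ahler hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Liu and Xu proved that the Hodge spectrum in a single degree $p$ determines $\CP^n$ among K\"ahler manifolds. We remove the K\"ahler hypothesis for all but $O(\sqrt n)$ of the degrees $0\le p\le n$. For $n\geq3$ and $1\le p<n-\sqrt n$, apart from one explicit degree and the pair $(p,n)=(2,8)$, the $p$-form spectrum determines $\CP^n$ among all closed Riemannian manifolds. Among Einstein manifolds it does so in every degree, including degree zero, again apart from $(2,8)$. The proof identifies the matrix-valued band invariant of the unknown manifold, which allows the exact and coexact spectra to be separated. It is completed by a sharp curvature inequality for manifolds with periodic geodesic flow.
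\end{abstract}

\section{Introduction}

Manifolds are closed and connected, and need not be orientable. We write $\Spec_p$ for the spectrum, with multiplicities, of the Hodge Laplacian $\Delta_p\ge0$ on complexified $p$-forms. The Fubini--Study metric $g_0$ is scaled to have holomorphic sectional curvature $4$, so its scalar curvature is $s_0=4n(n+1)$. We call $(\CP^n,g_0)$ the model. By Weyl's law, a manifold with the $p$-spectrum of the model has the same dimension and volume. Put
\[
 D=2n,\qquad d=2n-1,\qquad m=n-1,\qquad K=n-p,\qquad q=K^2-\frac{n(n+1)}3,
\]
and let
\[
 p_*=\Big\lfloor n-\sqrt{n(n+1)/3}\Big\rfloor+1
\]
be the least degree for which $q<0$.

\begin{theorem}\label{main}
Let $n\ge3$, $0\le p\le n$ and $(p,n)\ne(2,8)$. Let $(M,g)$ be a closed connected Riemannian manifold with $\Spec_p(M,g)=\Spec_p(\CP^n,g_0)$. Suppose that either
\begin{enumerate}
\item[(a)] $1\le p<n-\sqrt n$ and $p\ne p_*$, or
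\item[(b)] $g$ is Einstein.
\end{enumerate}
Then $(M,g)$ is isometric to $(\CP^n,g_0)$.
\end{theorem}

Part (a) assumes nothing about $M$ except its spectrum in one degree. It includes all the Pell pairs $q=0$, for which the first heat coefficient vanishes identically. The Chern--Weil identities of K\"ahler geometry are replaced by the following inequality, in which $s$ is the scalar curvature and norms are full tensor norms.

\begin{theorem}\label{curv}
Let $M$ be a closed Riemannian manifold of dimension $D\ge2$ whose unit-speed geodesic flow satisfies $G^\pi=I$. Then
\[
 \int_M\Big(\tfrac32|\Rm|^2+|\Ric|^2-5(D+2)s+4D(D-1)(D+2)\Big)dV\ge0 .
\]
Equality holds if and only if $M$ is locally symmetric and every Jacobi operator $R(\cdot,v)v$, $|v|=1$, has its eigenvalues on $v^\perp$ in $\{1,4\}$.
\end{theorem}

Theorem~\ref{main}(a) is proved in four steps.
\begin{enumerate}
\item \emph{From the spectrum to the holonomy.} The eigenvalues give $G^\pi=I$ and a decomposition $\Delta=A^2-X$, where $A$ has integer spectrum and $X$ has order zero. A character estimate and a fibre homotopy obstruction show that the holonomy of each closed geodesic is that of the model (Sections~\ref{sec:an} and~\ref{sec:hol}).
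\item \emph{From the holonomy to the band invariant.} The principal symbol of $X$ is quadratic in the generators of $\so(D)$, and its eigenvalues are known. A commutator inequality, which is an equality for the model, identifies it with the Casimir operator of a Lefschetz decomposition (Section~\ref{sec:band}).
\item \emph{From one spectrum to two.} The exact and coexact spectra of $\CP^n$ overlap, so the eigenvalues alone do not separate them. The Lefschetz structure gives Fredholm intertwiners that do. We obtain two equations for the three quadratic curvature integrals (Section~\ref{sec:sep}).
\item \emph{From two spectra to the metric.} These equations force equality in Theorem~\ref{curv} (Sections~\ref{sec:curv} and~\ref{sec:metric}).
\end{enumerate}

\paragraph{The remaining degrees.}
One expects the conclusion of Theorem~\ref{main} in every degree with no hypothesis on $g$. We do not prove this. Part (a) omits $p=0$, $p=p_*$, the degrees within $\sqrt n$ of the middle, and $(2,8)$. Section~\ref{sec:cons} records what the method gives in some of these cases.

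\section{Historical context and relation to earlier results}

Among K\"ahler manifolds, single-degree rigidity of $\CP^n$ was obtained in various ranges by Tanno \cite{Tanno}, Chen--Vanhecke \cite{CV}, Li \cite{Li} and others, and in all cases by Liu--Xu \cite{LX}, whose Section~2 gives the history. For general Riemannian competitors, the classical results of Patodi \cite{Patodi} and Donnelly \cite{Don} on Einstein and locally symmetric metrics use the spectra in several degrees together. Liu--Xu--Zhi \cite{LXZ} recently proved that any one degree determines $\RP^n$ among all Riemannian manifolds. Their proof ends with a rigidity theorem for metrics on real projective spaces with all geodesics closed, and no such theorem is known for $\CP^n$.

We take from \cite{LX} the use of Egorov's theorem to obtain periodicity, the description of the universal cover, and the idea of reading the holonomy from a Krawtchouk polynomial. In \cite{LX} the holonomy is determined for K\"ahler metrics and Pell pairs, so we need a different estimate and a different obstruction. The decomposition $\Delta=A^2-X$ and the averaging method are due to Weinstein \cite{We} and Colin de Verdi\`ere \cite{CdV}. Theorem~\ref{curv} is in the spirit of Green's inequality for total scalar curvature \cite{Green}, and its proof is a variant of the Birman--Schwinger bound on a multiplicity by a Hilbert--Schmidt norm.

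\section{Analytic preliminaries}\label{sec:an}

Until the end of Section~\ref{sec:sep}, $M$ has the $p$-spectrum of the model and $n\ge3$. Everything proved for $M$ applies to the model too. The symbol $\delta$ denotes the value of a quantity on $M$ minus its value on the model. Binomial coefficients with a negative lower index are zero.

\subsection{Heat coefficients}

Write $\Tr e^{-t\Delta_p}\sim(4\pi t)^{-n}\sum a_{j,p}t^j$. By \cite{Patodi,Gilkey},
\begin{equation}\label{heat}
\begin{split}
 a_{1,p}&=\Big[\frac16\binom Dp-\binom{D-2}{p-1}\Big]\int s,\\
 a_{2,p}&=\binom DpE_0+\binom{D-2}{p-1}E_1+\binom{D-4}{p-2}E_2,
\end{split}
\end{equation}
where
\begin{gather*}
 E_0=\tfrac1{360}\int(2|\Rm|^2-2|\Ric|^2+5s^2),\qquad
 E_1=\tfrac1{12}\int(-|\Rm|^2+6|\Ric|^2-2s^2),\\
 E_2=\tfrac12\int(|\Rm|^2-4|\Ric|^2+s^2).
\end{gather*}
The bracket in $a_{1,p}$ vanishes exactly when $q=0$. Up to a constant, the heat trace on coexact $k$-forms is the alternating sum of the heat traces in degrees $k,k-1,\dots,0$. Hence its coefficients are given by \eqref{heat} with $(D,p)$ replaced by $(d,k)$.

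\subsection{The period and the band operator}

Call a form on $\CP^n$ \emph{basic} if it is primitive and killed by $\dd^*$ and $(\dd^c)^*$. By the K\"ahler identities, the positive eigenspaces are generated from basic eigenforms of degrees $i\le n-1$ by $\dd$, $\dd^c$ and multiplication by the K\"ahler form. By Ikeda--Taniguchi \cite[Theorem 5.2]{IT}, the eigenvalues on basic $i$-forms have the form $4a(a+n-i)$ with $a$ a nonnegative integer. Putting $y=n-i$, we see that the positive eigenvalues of $\Delta_p$ have the form
\begin{equation}\label{branches}
 k^2-y^2,\qquad k,y\in\Z,\quad k\equiv y\pmod 2,\quad K\le y\le n.
\end{equation}

Let $U(t)=e^{-it\sqrt\Delta}$, acting on forms of all degrees. We regard principal symbols as functions on the unit tangent bundle $SM$. A subbundle or bundle map over $SM$ is called \emph{parallel} if it is preserved by Levi-Civita transport along the geodesic flow. We use two standard facts \cite{DG,JS}, also recalled in \cite[\S3]{LX}.
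\begin{itemize}
\item Conjugation by $U(t)$ moves principal symbols by parallel transport along $G^t$ (Egorov's theorem).
\item If $G^T=I$, then $U(T)\in\Psi^0$. Its symbol is a unimodular constant, the same in all degrees, times the holonomy at time $T$ acting on forms.
\end{itemize}
Let $A$ be $\sqrt\Delta$ rounded to the nearest integer, and put $X=A^2-\Delta$. Let $\Pi_y$ be the spectral projection of $X$ on $p$-forms for the interval $(y^2-\frac12,y^2+\frac12)$.

\begin{lemma}\label{period}
We have $G^\pi=I$. If $p\ge1$, the holonomy $H(v)$ at time $\pi$ satisfies $H^2=I$, and $A-\sqrt\Delta\in\Psi^{-1}$. Moreover $X,\Pi_y\in\Psi^0$, and for a constant $\mu$ with $|\mu|=1$,
\begin{equation}\label{Hsymbol}
 \mu\,\Lambda^pH=\sum_y(-1)^y\sigma_0(\Pi_y).
\end{equation}
\end{lemma}

\begin{proof}
Suppose that, on $p$-forms, $U(T)$ differs by a compact operator from an element of $\Psi^0$. Conjugation by $U(T)$ then fixes every scalar principal symbol, so $G^T=I$ by Egorov's theorem. By \eqref{branches}, $U(\pi)-(-1)^n$ is compact if $p=0$, which settles that case.

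Let $p\ge1$. By \eqref{branches}, $U(2\pi)-I$ is compact on $p$-forms. Thus $G^{2\pi}=I$, and the holonomy at time $2\pi$ acts on $\Lambda^p$ as a scalar. Since $0<p<D$, this holonomy is itself scalar, and it fixes $v$. So it is the identity, and $U(2\pi)\in I+\Psi^{-1}$ in all degrees. Up to a smoothing operator of finite rank, $A-\sqrt\Delta=(2\pi i)^{-1}\log U(2\pi)\in\Psi^{-1}$. Hence $X\in\Psi^0$.

Outside a finite-dimensional space of $p$-forms, $X$ has only the eigenvalues $y^2$ of \eqref{branches}. So $\Pi_y$ is a polynomial in $X$ up to finite rank, and $U(\pi)-\sum(-1)^y\Pi_y$ is compact. This gives $G^\pi=I$ and \eqref{Hsymbol}.
\end{proof}

Assume from now on that $p\geq1$. The \emph{band invariant} $X(v)=\sigma_0(X)(v)$ is a parallel Hermitian endomorphism of the exterior algebra. Write $e(\cdot)$ for exterior multiplication and $\iota(\cdot)$ for its adjoint. Since $X$ commutes with $\dd$ and $\dd^*$, the symbol $X(v)$ commutes with $e(v)$ and $\iota(v)$.

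In the model, $H=I$ on $\operatorname{span}(v,Jv)$ and $H=-I$ on its orthogonal complement $W$ \cite[\S5.1]{LX}. Let $\omega_0$ be the K\"ahler form of $W$. The projection onto basic $i$-forms has as symbol the projection onto the primitive part of $\Lambda^iW$. Hence $X(v)=(n-i)^2$ on the products of these forms with $v$, $Jv$ and powers of $\omega_0$. By the Lefschetz relations, this says that
\begin{equation}\label{modelX}
 X(v)=(n-j)^2+4e(\omega_0)\iota(\omega_0)\quad\text{on }\Lambda(v,Jv)\otimes\Lambda^jW.
\end{equation}

Let $\mathcal U_r$ be the complex span of the products of at most $r$ elements of $\so(T_xM)$, acting on the whole exterior algebra as derivations.

\begin{lemma}\label{quadratic}
For every $v\in SM$ we have $X(v)\in\mathcal U_2$.
\end{lemma}

\begin{proof}
Since $\pi iX(v)=\sigma_{-1}(U(2\pi)-I)(v)$, we need the second term in the amplitude of the propagator. Work in local orthonormal frames. Call an amplitude \emph{admissible} if its first two homogeneous terms are $c\,\mathsf g$ and $\mathsf g\,u$, where $c$ is scalar, $\mathsf g$ takes values in $O(D)$ acting on forms, and $u$ takes values in $\mathcal U_2$. The spaces $\mathcal U_r$ are invariant under conjugation by $O(D)$, and an $r$-th derivative of $\mathsf g$ lies in $\mathsf g\,\mathcal U_r$.

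The connection form lies in $\mathcal U_1$ and the Weitzenb\"ock term lies in $\mathcal U_2$. So the symbol of $\sqrt\Delta$ is $|\xi|+b_0+b_{-1}+\cdots$, where $b_0$ is a scalar plus the connection term and $b_{-1}\in\mathcal U_2$. In the short-time parametrix for $U(t)$, the first transport equation gives a leading amplitude $c\,\mathsf g$, with $\mathsf g$ the parallel transport. The second transport equation has the same left side. Its source consists of terms with at most two derivatives of $c\,\mathsf g$, terms linear in $b_0$ and its derivatives with at most one derivative of $c\,\mathsf g$, and $b_{-1}c\,\mathsf g$. These lie in $\mathsf g\,\mathcal U_2$, so by Duhamel's formula the amplitude is admissible.

Write $U(2\pi)$ as a product of short-time propagators, and insert scalar microlocal partitions of unity. Composition of Fourier integral operators and changes of phase function are computed by stationary phase. Its first correction involves at most two derivatives of the product of the leading amplitudes, with scalar coefficients. Admissibility is therefore preserved, and the factors $\mathsf g$ are multiplied. Thus $U(2\pi)$ is a finite sum of pseudodifferential operators with admissible symbols in which $\mathsf g=H^2=I$. Its symbol of order $-1$ lies in $\mathcal U_2$.
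\end{proof}

\subsection{Multiplicities attached to a parallel bundle}

For $B\in\Psi^0$ put $\langle B\rangle_t=\operatorname{Vol}(M)^{-1}\Tr(Be^{-tA^2})$. We write $\simeq$ for equality up to $O(1)$ as $t\downarrow0$. The limit of $(4\pi t)^n\langle B\rangle_t$ is the mean of $\tr\sigma_0(B)$ over $SM$. The functions $\langle\Pi_y\rangle_t$ are spectral invariants. In particular, $X(v)$ has the same eigenvalues and multiplicities on $\Lambda^p$ as in the model.

\begin{lemma}\label{mult}
Every parallel subbundle $E$ of the exterior algebra over $SM$ is the range of the symbol of an orthogonal projection $\Pi_E\in\Psi^0$ commuting with $A$. Up to $\simeq$, the function $\Theta(E)=\langle\Pi_E\rangle_t$ is independent of the choice of $\Pi_E$, invariant under parallel isomorphisms, and additive under orthogonal sums.
\end{lemma}

\begin{proof}
If $B\in\Psi^0$ has parallel symbol, then $\frac1{2\pi}\int_0^{2\pi}e^{itA}Be^{-itA}dt$ has the same symbol and commutes with $A$. Apply this to a self-adjoint quantization of the projection onto $E$. The result has essential spectrum in $\{0,1\}$, and its spectral projection for $(\frac12,\infty)$ is the required $\Pi_E$. For a subbundle of $E$, the construction can be carried out inside the range of $\Pi_E$, which gives additivity.

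Given a parallel isomorphism $E\to E'$, quantize it, average, and compress by $\Pi_E$ and $\Pi_{E'}$. The result is a Fredholm operator between their ranges, and it commutes with $A$. So it is an isomorphism on all but finitely many eigenspaces of $A$. This proves invariance and, with $E=E'$, independence of the choice.
\end{proof}

Since $G^\pi=I$, the universal cover $\widetilde M$ is compact, and its time-$\pi$ flow is induced by a deck transformation of order at most two \cite[\S4]{LX}. So $U(2\pi)$ is pseudodifferential on $\widetilde M$ too. The operators on $M$ are the restrictions of those on $\widetilde M$ to invariant forms, and they have the same complete local symbols. The kernel of $Be^{-tA^2}$ is bounded away from the diagonal, uniformly in $t$. Hence passing to $\widetilde M$ changes $\langle B\rangle_t$ only by $O(1)$. The operators $(X-y^2)\Pi_y$ and $I-\sum\Pi_y$ on $p$-forms remain smoothing.

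\section{The spectrum determines the return holonomy}\label{sec:hol}

In Sections~\ref{sec:hol}--\ref{sec:sep} we assume $1\le p<n-\sqrt n$, that is, $p\geq 1$ and $K^2>n$.

\subsection{A Krawtchouk estimate}

An involution of $\R^D$ with $j$ negative eigenvalues has trace $\binom Dpf_j$ on $\Lambda^p$, where
\[
 f_j=\binom Dp^{-1}[z^p](1-z)^j(1+z)^{D-j}.
\]

\begin{lemma}\label{kraw}
We have $f_2>0$, and $|f_j|=f_2$ only for $j=2$ and $j=D-2$.
\end{lemma}

\begin{proof}
Put $a=K/n$, so that $a<1$ and $Da^2>2$. We use the classical identities \cite[\S6]{LX}
\[
 (D-j)f_{j+1}=Daf_j-jf_{j-1},\qquad f_{D-j}=(-1)^pf_j.
\]
They give $f_0=1$, $f_1=a$ and $f_2=(Da^2-1)/(D-1)$, so $1/(D-1)<f_2<f_1$. The ratio
\[
 b=\frac{f_3}{f_2}=a\,\frac{D-2/f_2}{D-2}
\]
therefore satisfies $|b|<a$. It remains to treat $4\le j\le n$, so let $D\ge8$.

Set $Q_j=f_j^2+f_{j+1}^2-2af_jf_{j+1}$. The recurrence gives
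\[
 Q_j-Q_{j-1}=-(1-j/n)(f_{j+1}-f_{j-1})^2.
\]
Hence $(1-a^2)f_j^2\le Q_{j-1}\le Q_3$ for $4\le j\le n$. It suffices to show that
\[
 Q_3=f_2^2\Big[(1-a^2)b^2+\frac{9(1-ab)^2}{(D-3)^2}\Big]<(1-a^2)f_2^2.
\]
Since $(1-ab)^2=(1-a^2)(1-b^2)+(a-b)^2$, this is equivalent to
$9(a-b)^2<D(D-6)(1-a^2)(1-b^2)$. That inequality follows from $|b|<a$, from $(D-6)(D-2)^2\ge72$, and from
\[
 (a-b)^2=\frac{4D(1-a^2)^2}{(D-2)^2}\cdot\frac{Da^2}{(Da^2-1)^2}<\frac{8D(1-a^2)^2}{(D-2)^2}.\qedhere
\]
\end{proof}

\subsection{A fibre homotopy obstruction}

\begin{lemma}\label{obstruction}
The $(-1)$-eigenspace of $H$ does not have dimension two.
\end{lemma}

\begin{proof}
Suppose that it does. By the Bott--Samelson--McCleary theorem \cite[Theorem 7.37]{Besse}, \cite{McC}, $\widetilde M$ has the integral cohomology ring of a simply connected compact rank-one symmetric space. Since $\det H=1$, the deck transformation inducing the time-$\pi$ flow preserves orientation. It acts by a sign on the generator of the ring and by $+1$ on its top power, so its Lefschetz number is nonzero. It is therefore trivial, and we may assume that $M$ is simply connected.

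Fix $x\in M$. Let $\tau$ be the tautological line bundle over $\RP^d=S_xM/\pm$, and let $z=w_1(\tau)$. Since $H(-v)=H(v)^{-1}=H(v)$, the trivial bundle $T_xM$ over $\RP^d$ splits into eigenbundles $T_+\oplus T_-$, with $\tau\subset T_+$. A plane bundle is classified by $w_1$ and its twisted Euler class, so over $\RP^d$ it is a sum of line bundles. Thus $T_-\cong l\tau\oplus\R^{2-l}$. The bundle $T_+/\tau$ has rank $D-3$ and total Stiefel--Whitney class $(1+z)^{-1-l}$. For $l=0,1$ this class has a nonzero term in degree $D-2$. Hence $T_-\cong2\tau$.

The map $f([v])=\exp_x(\pi v/2)$ is well defined on $\RP^d$. The parallel transports from $x$ to $f([v])$ in the directions $v$ and $-v$ differ by $H(v)$. Therefore
\[
 f^*TM\cong T_+\oplus(T_-\otimes\tau),
\]
which is stably $-2\tau$. In particular $f^*w_2(M)=z^2\ne0$. So $M$ has the cohomology ring of $\CP^n$, and a generator of $H^2$ defines a homotopy equivalence $M\to\CP^n$. Its composite with $f$ pulls the Hopf bundle back to $2\tau$.

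The stable fibre homotopy type of the tangent sphere bundle is a homotopy invariant \cite{At}. So $(2n+2)\tau$ and $-2\tau$ agree in the reduced group $J(\RP^d)$. By Adams \cite{Ad}, $\tau$ has order $2^\varphi$ in this group, where $\varphi$ counts the integers in $[1,d]$ congruent to $0,1,2$ or $4$ modulo $8$. Thus $2^\varphi$ divides $2n+4$. This is false for $n=3,4$, where $\varphi=3$. It is false for $n\ge5$, where $2^\varphi\ge2^{n-1}>2n+4$.
\end{proof}

Take traces in \eqref{Hsymbol} and compare with the model. The two lemmas show that $H=-I$ on a parallel bundle $W$ of rank $2m$, that $H=I$ on the orthogonal plane, and that $\mu$ has its model value.

In the next two sections we work on $\widetilde M$. Its unit tangent bundle is simply connected. So there is a parallel unit section $J\perp v$ of the fixed plane, and $N:=v^\perp=\R J\oplus W$.

\section{The band invariant is that of the model}\label{sec:band}

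\begin{proposition}\label{band}
Let $p\ge2$. There is a parallel section $\omega$ of $\Lambda^2W$, which at each $v$ is the K\"ahler form of an orthogonal complex structure on $W$, such that
\[
 X(v)=(n-j)^2+4e(\omega)\iota(\omega)\quad\text{on }\Lambda(v,J)\otimes\Lambda^jW.
\]
\end{proposition}

We assume $p\geq2$ throughout this section.

\subsection{A normal form}

Fix $v$ and an orthonormal basis of $W$. Write $e_a,\iota_a$ for the operators of the basis vectors, and $e_I,\iota_I$ for those of the induced basis of $\Lambda^iW$. For $Z\in\operatorname{End}(\Lambda^iW\otimes\C)$ with $i\le2$, put $\widehat Z=\sum Z_{II'}e_I\iota_{I'}$, and call $i$ the \emph{order} of $Z$. For $i=1,2$, call $Z$ \emph{traceless} if its contraction over one pair of indices vanishes.

The scalars and the traceless elements of orders one and two are inequivalent irreducible $U(2m)$-modules. By Schur's lemma, the corresponding operators on $\Lambda^jW$ are mutually orthogonal for the Hilbert--Schmidt product. On each of these modules we also have
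\begin{equation}\label{schur}
 \big\|\widehat Z|_{\Lambda^j}\big\|^2=\binom{2m-2i}{j-i}|Z|^2,\qquad
 \sum_a\iota_a\widehat Ze_a=(2m-j-i)\widehat Z\quad\text{on }\Lambda^jW.
\end{equation}
The constants are found by testing on $1$, $e_1\iota_2$ and $e_1e_2\iota_3\iota_4$.

The operator $X(v)$ commutes with $e(v)$, $\iota(v)$, the holonomy and the degree. So it acts trivially on the factor $\Lambda(v)$, and it commutes with the reflections in $v$ and in $J$. Let $X_j^-$ and $X_j^+$ be its restrictions to $\Lambda^jW$ and to $J\wedge\Lambda^jW\cong\Lambda^jW$. Put $h=j-m$.

\begin{lemma}\label{normal}
We have
\begin{equation}\label{nf}
 X_j^\pm=\alpha+\beta h^2\pm\theta h+\widehat{S_j^\pm}+\widehat B,\qquad S_j^\pm=ib+hS\pm T.
\end{equation}
Here $\alpha,\beta,\theta$ are real, $b$ is real skew, $S$ and $T$ are real symmetric traceless of order one, and $B$ is real symmetric traceless of order two. As a function of $k$, the trace of $X(v)$ on $\Lambda^kN$ is a linear combination of $\binom dk$ and $\binom{d-2}{k-1}$.
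\end{lemma}

\begin{proof}
Put $L_{uw}=e(u)\iota(w)-e(w)\iota(u)$. By Lemma~\ref{quadratic}, the Hermitian operator $X(v)$ is a real constant, plus $i$ times a real linear form in these generators, plus a real symmetric quadratic form in them. Average this expression over the two reflections. There remain terms in $\so(W)$ alone, a multiple of $L_{vJ}^2$, and sums $\sum c_{ab}L_{ua}L_{ub}$ with $u\in\{v,J\}$ and $c$ real symmetric. With $\varepsilon_u=2e(u)\iota(u)-1$,
\[
 \sum c_{ab}L_{ua}L_{ub}=\varepsilon_u(\widehat c-\tfrac12\tr c)-\tfrac12\tr c,\qquad
 L_{vJ}^2=\tfrac12(\varepsilon_v\varepsilon_J-1).
\]
The terms containing $\varepsilon_v$ sum to zero, because $X(v)$ acts trivially on $\Lambda(v)$. Thus $X(v)$ is at most quadratic in $\so(N)$. Its average over $O(N)$ is an affine function of the Casimir $k(d-k)$, which proves the last assertion.

The term with $u=J$ has the form $\pm(\theta h+\widehat T)$, up to a constant. Normal ordering writes the quadratic term in $\so(W)$ as $f(h)+\widehat{S'}+h\widehat S+\widehat B$, with $f$ quadratic and $S',S,B$ real symmetric traceless. This term is invariant under conjugation by the Hodge star of $W$, which changes the signs of $h$, $\widehat{S'}$ and $\widehat S$ and preserves the traceless operators of order two. So $f$ is even and $S'=0$.
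\end{proof}

In the model $\theta$, $b$, $S$ and $T$ vanish, since the contraction of $\omega_0\otimes\omega_0$ is scalar.

On $\Lambda^p$, the operator $X(v)$ is the sum of its \emph{even part} $X_p^-\oplus X_{p-2}^+$ and its \emph{odd part} $X_{p-1}^-\oplus X_{p-1}^+$. These are its restrictions to the two eigenspaces of $\Lambda^pH$. By \eqref{Hsymbol}, each part has the same spectrum as in the model. In each of the four blocks $X_j^\pm$, the eigenvalues are numbers $y^2$ with $y\equiv n-j\pmod2$ and $y\ge K$.

\subsection{The scalar terms}

Put $w_j=\binom{2m}j$. Since $p-1=m-K$,
\begin{equation}\label{ratios}
 \frac{w_p}{w_{p-1}}=\frac{m+K}{m-K+1},\qquad \frac{w_{p-2}}{w_{p-1}}=\frac{m-K}{m+K+1}.
\end{equation}
We shall use the following observation twice.
\begin{quote}
$(*)$ If $c_0+c_1h^2$ has trace zero on both $\Lambda^{p-1}W$ and $\Lambda^pW\oplus\Lambda^{p-2}W$, then $c_0=c_1=0$.
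\end{quote}
Indeed, the conditions are $c_0=-c_1K^2$ and $c_1[(2K-1)w_p-(2K+1)w_{p-2}]=0$. By \eqref{ratios}, the bracket is a positive multiple of $K^2(4m+1)-m(m+1)$, which is positive.

\begin{lemma}\label{means}
We have $\theta=\delta\alpha=\delta\beta=0$.
\end{lemma}

\begin{proof}
\emph{The case $q\ne0$.} By \eqref{heat}, the mean of $s$ is $s_0$. The projection onto coexact $k$-forms commutes with $A$, and its symbol has range $\Lambda^kN$. Since $e^{-tA^2}=e^{-t\Delta}e^{-tX}$,
\[
 \Theta(\Lambda^kN)=(4\pi t)^{-n}\Big[\binom dk+t\,\kappa(\Lambda^kN)+o(t)\Big],
\]
where, with a bar denoting the mean over the unit tangent bundle,
\begin{equation}\label{kappa}
 \kappa(\Lambda^kN)=\Big[\frac16\binom dk-\binom{d-2}{k-1}\Big]s_0-\overline{\tr X|_{\Lambda^kN}}.
\end{equation}
By Lemma~\ref{normal}, this equals $c\binom dk+c'\binom{d-2}{k-1}$ for constants $c,c'$. There is a parallel isomorphism $\Lambda^kN\cong\Lambda^kW\oplus\Lambda^{k-1}W$. By Lemma~\ref{mult} and induction, $\Theta(\Lambda^jW)$ has a similar expansion, with
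\[
 \kappa(\Lambda^jW)=c\binom{2m}j+c'\binom{2m-2}{j-1}=w_j\Big(c+c'\frac{m^2-h^2}{2m(2m-1)}\Big).
\]
The functions $2\Theta(\Lambda^{p-1}W)$ and $\Theta(\Lambda^pW)+\Theta(\Lambda^{p-2}W)$ are the sums of $\langle\Pi_y\rangle_t$ over the two parities of $y$. They therefore agree with those of the model, and $(*)$ gives $\delta c=\delta c'=0$.

By \eqref{kappa}, the mean traces of $X$ on $\Lambda^{p-1}N$ and $\Lambda^pN$ have their model values. These two traces are continuous and integer valued, hence constant. The trace of the odd part gives $\delta\alpha=-K^2\delta\beta$. Using \eqref{ratios}, the other two trace equations become
\begin{align*}
 (2K^2+2K-m)\theta&=-(2K+1)(m-K)\,\delta\beta,\\
 (2K^2-2K-m)\theta&=(2K-1)(m+K)\,\delta\beta.
\end{align*}
All the factors in parentheses are positive, so $\theta=\delta\beta=0$.

\emph{The case $q=0$.} Put $j=p-1$ and $x=j/2m$. Since $p<4n/9$, we have $x<2/9$. The odd part has the eigenvalue $(K+1)^2$ with multiplicity $2(w_j-w_{j-2})$. Therefore
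\[
 X_j^+-X_j^-=2(\widehat T-K\theta)
\]
has rank at most $2w_{j-2}$. Moreover
\[
 2w_{j-2}\le\frac{2x}{(1-x)^3}\binom{2m-2}{j-1}<\binom{2m-2}{j-1}.
\]
Diagonalize $T$. If two of its eigenvalues differ, exchanging the two eigenvectors gives $\binom{2m-2}{j-1}$ disjoint pairs of basis monomials, and $\widehat T-K\theta$ kills at most one member of each pair. This contradicts the rank bound. So $T=0$, and the rank bound then forces $\theta=0$. Now $(*)$ gives $\delta\alpha=\delta\beta=0$.
\end{proof}

\subsection{A commutator inequality}

\begin{lemma}\label{neighbour}
We have $b=S=T=0$, so that $X_j^+=X_j^-=:X_j$. For $j=p-2$ and $j=p-1$, each $e_a$ maps the $y^2$-eigenspace of $X_j$ into the sum of the $(y\pm1)^2$-eigenspaces of $X_{j+1}$.
\end{lemma}

\begin{proof}
For positive integers $y,y'$ of opposite parity,
\[
 \phi(y,y')=(y^2-y'^2)^2-2(y^2+y'^2)+1=\big((y-y')^2-1\big)\big((y+y')^2-1\big)
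\]
is nonnegative, and it vanishes only when $|y-y'|=1$. Let $(Z,Z')$ be one of the two pairs $(X_{p-1}^-,X_p^-)$ and $(X_{p-2}^+,X_{p-1}^+)$, acting on $\Lambda^jW$ and $\Lambda^{j+1}W$. Denote the eigenprojections by $\pi_y$ and $\pi'_{y'}$, and put
\[
 \mathcal Q=\sum_{a,y,y'}\phi(y,y')\,\|\pi'_{y'}e_a\pi_y\|^2\ge0.
\]
In the model $\mathcal Q=0$, because $e_a$ changes the primitive degree by $\pm1$.

The operators $\sum\iota_ae_a$ and $\sum e_a\iota_a$ are scalar in each degree. So $\mathcal Q$ differs from
\[
 \sum_a\|Z'e_a-e_aZ\|^2=(j+1)\|Z'\|^2+(2m-j)\|Z\|^2-2\sum_a\tr(\iota_aZ'e_aZ)
\]
by a function of the traces of $Z$ and $Z'$. By \eqref{schur}, the three orders in \eqref{nf} contribute separately to this sum. The contribution of order two is
\[
 2\Big[\binom{2m-4}{j-1}+\binom{2m-4}{j-2}\Big]|B|^2.
\]
Since $S_{j+1}^\pm-S_j^\pm=S$, the contribution of order one is
\[
 \binom{2m-2}j|S_{j+1}^\pm|^2+\binom{2m-2}{j-1}|S_j^\pm|^2+j\binom{2m-2}j|S|^2.
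\]
All other terms have their model values, by Lemma~\ref{means}.

Let $V_i$ be the sum, over the four blocks, of the squared norms of the components of order $i$. Adding the inequalities $\mathcal Q\ge0$ for the two pairs gives
\[
 V_1+2\,\delta V_2+(2m-2)\binom{2m-2}{p-2}|S|^2\ge0.
\]
The trace of $X(v)^2$ on $\Lambda^p$ has its model value, so $V_1+\delta V_2=0$. Hence
\[
 (2m-2)\binom{2m-2}{p-2}|S|^2\ge V_1\ge2\binom{2m-2}{p-2}\big(|b|^2+K^2|S|^2+|T|^2\big),
\]
where the last expression is the contribution of the odd part. Since $K^2>n>m-1$, we get $b=S=T=0$. Then both quantities $\mathcal Q$ vanish, which is the second assertion.
\end{proof}

\subsection{Recovering the K\"ahler form of $W$}

\begin{proof}[Proof of Proposition~\ref{band}]
By the last two lemmas, $X_j$ differs from \eqref{modelX} only in its traceless part of order two. Hence
\[
 X_j=(n-j)^2+\widehat C,\qquad C=B+\frac{4m}{w_2}I,\qquad \tr C=4m.
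\]
On $\Lambda^{p-2}W$, the anticommutation relations give
\[
 Xe_ae_b-e_aXe_b+e_bXe_a+e_ae_bX=2e_ae_b+e(C\eta_{ab}),
\]
where $\eta_{ab}=e_ae_b1\in\Lambda^2W$. By Lemma~\ref{neighbour}, each term on the left changes $y$ by $0$ or $\pm2$. Since $(y\pm2)^2-2(y\pm1)^2+y^2=2$, the components of the left side that change $y$ are those of $2e_ae_b$. Thus
\begin{equation}\label{intertwine}
 X_p\,e(\eta)=e(\eta)X_{p-2}\qquad\text{for every }\eta\in\operatorname{im}C.
\end{equation}

Let $\eta$ be a real unit eigenvector of $C$ with nonzero eigenvalue. Compose \eqref{intertwine} with $\iota(\eta)$ and take traces. The commutator of $\iota(\eta)$ and $e(\eta)$ has order at most one, so it is orthogonal to $\widehat B$. With $x_j=\alpha+\beta h^2$, formula \eqref{schur} gives
\[
 \Big[\binom{2m-4}{p-2}-\binom{2m-4}{p-4}\Big]\langle B\eta,\eta\rangle=\binom{2m-2}{p-2}(x_{p-2}-x_p).
\]
The bracket is positive because $2\le p\le m$, and the right side has its model value. So every nonzero eigenvalue of $C$ equals the one in the model, which is $4m$. As $\tr C=4m$, it follows that $C=4\omega\otimes\omega$ with $\omega$ real and $|\omega|^2=m$. The contraction of $C$ is scalar, so $\omega$, viewed as a skew endomorphism, has square $-I$.

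The line $\R\omega$ is determined by $X(v)$, so it is smooth and parallel. It is trivial because $S\widetilde M$ is simply connected, and a section of constant length is parallel.
\end{proof}

\section{Why one spectrum determines the exact and coexact heat traces}\label{sec:sep}

\begin{proposition}\label{separate}
If $1\le p<n-\sqrt n$, the heat traces of $M$ on coexact $(p-1)$-forms and on coexact $p$-forms agree with those of the model up to $O(1)$.
\end{proposition}

\begin{proof}
Let $P$ be the projection onto exact $p$-forms. It commutes with $A$ and $\Pi_y$, and its symbol has range $v\wedge\Lambda^{p-1}N$. Define a parallel map $v\wedge\Lambda^{p-1}N\to\Lambda^pN$ by
\[
 v\wedge(\eta+J\wedge\eta')\longmapsto J\wedge\eta+\omega\wedge\eta',\qquad
 \eta\in\Lambda^{p-1}W,\quad\eta'\in\Lambda^{p-2}W.
\]
For $p\ge2$, Proposition~\ref{band} and the Lefschetz decomposition show that this map is injective and commutes with $X(v)$. The orthogonal complement of its image is the primitive part of $\Lambda^pW$, which is the whole $K^2$-eigenspace of $X(v)$ on $\Lambda^p$. For $p=1$ the map is $v\mapsto J$, and the same statements follow from \eqref{Hsymbol}, since only $y=n-1$ and $y=n$ occur.

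Lemma~\ref{mult} gives $\langle P\Pi_K\rangle_t\simeq0$, and $\langle P\Pi_y\rangle_t\simeq\langle(I-P)\Pi_y\rangle_t$ for $y>K$. Therefore
\[
 \operatorname{Vol}(M)^{-1}\Tr(Pe^{-t\Delta_p})\simeq\frac12\sum_{y>K}e^{ty^2}\langle\Pi_y\rangle_t.
\]
We have obtained this relation on $\widetilde M$, so it holds on $M$. Its right side is a spectral invariant. Exact $p$-forms and coexact $(p-1)$-forms have the same spectrum, and the trace on coexact $p$-forms follows by subtraction.
\end{proof}

\section{A sharp curvature inequality for periodic geodesic flows}\label{sec:curv}

This section does not use the spectrum. It requires no knowledge of the holonomy, the Morse index or the least period of a geodesic.

\begin{lemma}\label{hill}
Let $\gamma$ be a closed unit-speed geodesic of length $\pi$ along which every normal Jacobi field is $\pi$-periodic. Let $R(t)$ be the Jacobi operator on $\dot\gamma^\perp$. Then
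\[
 \int_0^\pi\tr\big[(R-1)(R-4)\big]\,dt\ge0.
\]
Equality holds only if $R$ is parallel with eigenvalues in $\{1,4\}$.
\end{lemma}

\begin{proof}
\emph{A Hilbert--Schmidt bound.} Consider the $L^2$ sections of the complexified normal bundle, of rank $r=D-1$, for the measure $dt/\pi$. The Jacobi fields form a subspace of dimension $2r$. Let $\mathcal P$ be the orthogonal projection onto it.

Choose an orthonormal basis of parallel fields $\zeta$ that are eigenvectors of the holonomy. The periodic sections of the form $u=e^{i\nu t}\zeta$ are an orthonormal basis of $L^2$. For every Jacobi field $Y$,
\[
 \langle Y,Ru\rangle=\langle-Y'',u\rangle=\nu^2\langle Y,u\rangle.
\]
So $\mathcal Pu=\mathcal P\ell_u(R)u$ for any real affine function $\ell_u$ with $\ell_u(\nu^2)=1$. Consequently
\begin{equation}\label{bessel}
 2r=\sum_u\|\mathcal Pu\|^2\le\sum_u\|\ell_u(R)u\|^2.
\end{equation}

\emph{The choice of the affine functions.} For a given $\zeta$ there is $\phi\in[0,1]$ such that the values of $|\nu|$ are
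\[
 \nu_0=\phi,\quad\nu_1=2-\phi,\quad\nu_2=2+\phi,\quad\nu_3=4-\phi,\quad\dots,\qquad\nu_i\ge i.
\]
Take $\ell_1=1$. For $i\ne1$ take $\ell_i(x)=(x-c_i)/(\nu_i^2-c_i)$, where $c_0=4$ and $c_2=1$. For $i\ge3$ take $c_i=1$ if $\phi\ge\frac12$, and $c_i=4$ otherwise. Then
\[
 \sum_i\ell_i(x)^2=1+a(x-1)^2+b(x-4)^2.
\]
If $\phi\ge\frac12$, then $b=(4-\phi^2)^{-2}\le\frac19$ and
\[
 a\le\Big(\frac4{21}\Big)^2+\sum_{i\ge3}\frac1{(i^2-1)^2}<0.04+0.03<\frac19.
\]
If $\phi<\frac12$, then $a=(\nu_2^2-1)^{-2}\le\frac19$ and
\[
 b\le\Big(\frac4{15}\Big)^2+\Big(\frac4{33}\Big)^2+\sum_{i\ge4}\frac1{(i^2-4)^2}<0.072+0.015+0.02<\frac19.
\]
Since $(x-1)^2+(x-4)^2=9+2(x-1)(x-4)$, inequality \eqref{bessel} gives
\[
 2r\le2r+\frac2{9\pi}\int_0^\pi\tr\big[(R-1)(R-4)\big]\,dt.
\]

\emph{Equality.} For each $\zeta$, one of $a,b$ is strictly less than $\frac19$. So equality forces $R\zeta\equiv\zeta$ or $R\zeta\equiv4\zeta$.
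\end{proof}

\begin{proof}[Proof of Theorem~\ref{curv}]
Since $G^\pi=I$, Lemma~\ref{hill} applies to every geodesic. Integrate over $SM$, using the invariance of Liouville measure. The means of $\tr R$ and $\tr R^2$ over a unit tangent sphere are
\[
 \frac sD\qquad\text{and}\qquad\frac{\frac32|\Rm|^2+|\Ric|^2}{D(D+2)}.
\]
This gives the inequality, and shows that equality holds when all the eigenvalues lie in $\{1,4\}$. Conversely, equality implies that the eigenvalues lie in $\{1,4\}$ and that $(\nabla_vR)(\cdot,v)v=0$ for all $v$. The latter condition is equivalent to local symmetry \cite[Proposition 2.35]{Besse}.
\end{proof}

\section{The metric is determined by two heat traces}\label{sec:metric}

\begin{proof}[Proof of Theorem~\ref{main}]
\emph{Total scalar curvature.} If $p=0$ or $K^2\le n$, then $q\ne0$, so $\delta\int s=0$ by \eqref{heat}. In the other cases Proposition~\ref{separate} applies. The two multipliers of $\int s$ that it provides are positive multiples of
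\[
 \frac16-\frac{k(d-k)}{d(d-1)},\qquad k=p-1,\ p.
\]
They do not both vanish, so again $\delta\int s=0$.

By Lemma~\ref{period} and Theorem~\ref{curv}, the three quantities
\[
 I_1=\delta\!\int\big(\tfrac32|\Rm|^2+|\Ric|^2\big),\qquad
 I_2=\int\Big|\Ric-\frac sDg\Big|^2,\qquad
 I_3=\int(s-s_0)^2
\]
are nonnegative. It suffices to show that $I_1=0$. In that case $\widetilde M$ is a symmetric space with curvature in $[1,4]$, hence of rank one. The value of $s$ shows that the Jacobi eigenvalue $4$ is simple. So $\widetilde M$ is the model, and equality of volumes gives $M=\widetilde M$.

\emph{The two equations.} Let $p\ge1$ and $K^2>n$. By Proposition~\ref{separate} and \eqref{heat}, the polynomial
\[
 \delta E_0+\frac x{d(d-1)}\,\delta E_1+\frac{x(x-d+1)}{d(d-1)(d-2)(d-3)}\,\delta E_2
\]
vanishes at the two distinct points $x=p(d-p)$ and $x=(p-1)(d-p+1)$. Put $\xi=3q/d$. Comparing coefficients gives, for some real $c$,
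\begin{gather*}
 \delta E_0=c(\xi-n)(\xi-n+3),\qquad \delta E_1=12c(n-1)(\xi-n+3),\\
 \delta E_2=36c(n-1)(n-2)(2n-3)/d.
\end{gather*}
From the definitions of the $E_i$,
\begin{gather*}
 I_1=120\,\delta E_0+30\,\delta E_1+\tfrac{20}3\delta E_2,\qquad
 I_3=60\,\delta E_0-6\,\delta E_1-\tfrac53\delta E_2,\\
 I_2+I_3/D=30\,\delta E_0+3\,\delta E_1+\tfrac16\delta E_2.
\end{gather*}
Substitution yields
\begin{equation}\label{ray}
 I_1=120cF_1,\qquad I_2=\frac{6(n-1)}ncF_2,\qquad I_3=12cF_3,
\end{equation}
where
\begin{align*}
 F_1&=\xi^2+n\xi+n-\frac3d,\\
 F_2&=5\xi^2-(4n-21)\xi-\frac{2(n-6)(n+1)}d,\\
 F_3&=5\xi^2-(16n-21)\xi+6n^2-19n-\frac{9n-12}d.
\end{align*}
If two of the $F_i$ have strictly opposite signs, then $c=0$ and $I_1=0$.

\emph{The degrees $p<p_*$.} Here $0\le\xi\le n-3$, so $F_1>0$. At $\xi=n-3$, which is the case $p=1$, we have $F_3=-5(n-1)(n-2)(2n-3)/d<0$.

Let $n\ge9$ and $\xi_1=(4n-21)/5$. Then $F_2<0$ on $[0,\xi_1]$. Also
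\[
 F_3(\xi_1)=-\frac{n(18n-157)}5-\frac{9n-12}d<0,
\]
so $F_3<0$ on $[\xi_1,n-3]$ by convexity.

For $n\le8$ and $p\ge2$, the only pairs other than $(2,8)$ are $(p,n)=(2,6),(2,7),(3,8)$. They have $\xi=\frac6{11},\frac{19}{13},\frac15$ and $F_2=-\frac{18}{121},-\frac{132}{169},-\frac{22}5$, respectively.

\emph{The degrees $p\ge p_*$.} Here $\xi<0$. Also $p\ge2$, so $K^2>n$ forces $n\ge5$. Hence $F_3>0$.

Suppose that $p>p_*$, and put $K_0=\sqrt{n(n+1)/3}$. From $\sqrt n<K<K_0-1$ we obtain
\[
 -\frac n2<\xi<-\frac{6K_0-3}{2n-1}<-\sqrt3.
\]
Therefore $F_1<3-(\sqrt3-1)n<0$. This completes the proof of (a).

\emph{Einstein metrics.} Now $I_2=I_3=0$. If $p=p_*$ and $K^2>n$, then $F_3>0$ gives $c=0$. The remaining cases are $p=0$ and $K^2\le n$. In these, equality of $a_{2,p}$ gives
\[
 \Big[\frac1{180}\binom Dp-\frac1{12}\binom{D-2}{p-1}+\frac12\binom{D-4}{p-2}\Big]\,\delta\!\int|\Rm|^2=0.
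\]
The bracket is positive. This is clear for $p=0$. For $K^2\le n$ it follows from
\[
 \binom{D-4}{p-2}\Big/\binom{D-2}{p-1}=\frac{(n-1)^2-K^2}{(2n-2)(2n-3)}\ge\frac16,
\]
where for $n=3$ we use $K\le1$. Thus $I_1=0$, which proves (b).
\end{proof}

\section{Consequences: spectral tails, the degree $p_*$, and functions}\label{sec:cons}

The proof uses the spectrum only through compactness statements and through negative powers of $t$ in heat traces. So Theorem~\ref{main} remains true if the two spectra agree only above a finite threshold.

Suppose that $p=p_*<n-\sqrt n$. By \eqref{ray}, rigidity holds with no further hypothesis whenever $F_1\le0$ or $F_2<0$. In all cases it holds among metrics of constant scalar curvature. For $(p,n)=(2,8)$ we have $\xi=12/5$ and $F_2=F_3=0$. So an isospectral manifold is Einstein, but the two equations do not determine $I_1$.

For functions, the Einstein hypothesis can be weakened, and the argument applies to the other projective spaces as well.

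\begin{proposition}
Let $M_0$ be a complex or quaternionic projective space, or the Cayley plane, with its symmetric metric, and let $D=\dim M_0\ge4$. Suppose that $\Spec_0(M,g)=\Spec_0(M_0)$ and that
\[
 \int_M\Big|\Ric-\frac sDg\Big|^2\le\Big(\frac32-\frac1D\Big)\int_M(s-\bar s)^2,
\]
where $\bar s$ is the mean of $s$. Then $M$ is isometric to $M_0$. In particular, this holds if $M$ is Einstein.
\end{proposition}

\begin{proof}
Scale $M_0$ to have maximal sectional curvature $4$. Its eigenvalues are then $4k(k+l)$ for a fixed integer $l$ \cite[Chapter 8]{Besse}. So $U(\pi)-(-1)^l$ is compact, and $G^\pi=I$ on $M$ as in Lemma~\ref{period}. The volume and the total scalar curvature are those of $M_0$. Define $I_1,I_2,I_3$ relative to $M_0$. The equation $\delta E_0=0$ reads
\[
 I_1=\frac52\Big[I_2-\Big(\frac32-\frac1D\Big)I_3\Big].
\]
Thus $I_1\le0$, and equality holds in Theorem~\ref{curv}. The dimension and the scalar curvature identify the rank-one symmetric space $\widetilde M$ with $M_0$, and the volume gives $M=\widetilde M$.
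\end{proof}

\begin{thebibliography}{99}
\bibitem{Ad} J. F. Adams, On the groups $J(X)$, II, \emph{Topology} 3 (1965), 137--171.
\bibitem{At} M. F. Atiyah, Thom complexes, \emph{Proc. London Math. Soc.} 11 (1961), 291--310.
\bibitem{Besse} A. L. Besse, \emph{Manifolds all of whose geodesics are closed}, Springer, 1978.
\bibitem{CV} B.-Y. Chen and L. Vanhecke, The spectrum of the Laplacian of K\"ahler manifolds, \emph{Proc. Amer. Math. Soc.} 79 (1980), 82--86.
\bibitem{CdV} Y. Colin de Verdi\`ere, Sur le spectre des op\'erateurs elliptiques \`a bicaract\'eristiques toutes p\'eriodiques, \emph{Comment. Math. Helv.} 54 (1979), 508--522.
\bibitem{Don} H. Donnelly, Symmetric Einstein spaces and spectral geometry, \emph{Indiana Univ. Math. J.} 24 (1974), 603--606.
\bibitem{DG} J. J. Duistermaat and V. Guillemin, The spectrum of positive elliptic operators and periodic bicharacteristics, \emph{Invent. Math.} 29 (1975), 39--79.
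\bibitem{Gilkey} P. B. Gilkey, \emph{Invariance theory, the heat equation, and the Atiyah--Singer index theorem}, 2nd ed., CRC Press, 1995.
\bibitem{Green} L. W. Green, Auf Wiedersehensfl\"achen, \emph{Ann. of Math.} 78 (1963), 289--299.
\bibitem{IT} A. Ikeda and Y. Taniguchi, Spectra and eigenforms of the Laplacian on $S^n$ and $P^n(\C)$, \emph{Osaka J. Math.} 15 (1978), 515--546.
\bibitem{JS} D. Jakobson and A. Strohmaier, High energy limits of Laplace-type and Dirac-type eigenfunctions and frame flows, \emph{Comm. Math. Phys.} 270 (2007), 813--833.
\bibitem{Li} P. Li, The spectral rigidity of complex projective spaces, revisited, \emph{Math. Z.} 290 (2018), 1115--1143.
\bibitem{LX} K. Liu and H. Xu, A proof of the spectral rigidity for complex projective space, arXiv:2611.03536.
\bibitem{LXZ} K. Liu, H. Xu and Y. Zhi, Real projective space is determined by the spectrum on forms of any one degree, arXiv:2612.23989.
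\bibitem{McC} J. McCleary, On the mod $p$ Betti numbers of loop spaces, \emph{Invent. Math.} 87 (1987), 643--654.
\bibitem{Patodi} V. K. Patodi, Curvature and the fundamental solution of the heat operator, \emph{J. Indian Math. Soc.} 34 (1970), 269--285.
\bibitem{Tanno} S. Tanno, Eigenvalues of the Laplacian of Riemannian manifolds, \emph{T\^ohoku Math. J.} 25 (1973), 391--403.
\bibitem{We} A. Weinstein, Asymptotics of eigenvalue clusters for the Laplacian plus a potential, \emph{Duke Math. J.} 44 (1977), 883--892.
\end{thebibliography}

\end{document}
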